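\documentclass[a4paper,12pt]{amsbook}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\renewcommand{\thechapter}{\Roman{chapter}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\V}{\mathbb V}\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{On generators of fundamental groups in congruence towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a smooth projective complex variety
carrying a family whose period map has rank $r\geq2$. We prove that if
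$\Gamma'$ is any subgroup of finite index in the congruence subgroup of level
$p^m$, then every finite quotient of $\Gamma'$ of order prime to $p$ is
generated by $O(p^{-(r-1)m}[\Gamma:\Gamma'])$ elements. Thus the prime-to-$p$
rank gradient vanishes. For surfaces, it follows that L\"uck's approximation
theorem holds in these towers in all degrees and in every characteristic
different from $p$.

The proof studies a generic curve in the variety at a Gauss valuation above
$p$. Hodge--Tate theory shows that in a cover of level $p^m$ this curve has no
points of small degree. We then show that a curve without points of small
degree over a strictly henselian field has a small prime-to-$p$ fundamental
group.
\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}
\renewcommand{\thesection}{\thechapter}

The subject of this paper is the growth of fundamental groups in towers of
finite covers of an algebraic variety. For a group $\Gamma$, let $d(\Gamma)$ be
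its minimal number of generators. For a prime $p$, let $d_{p'}(\Gamma)$ be the
supremum of $d(G)$ over the finite quotients $G$ of $\Gamma$ of order prime to
$p$. If $\Gamma$ is finitely generated and $\ell\neq p$, then
\begin{equation}\label{chain}
\dim H_1(\Gamma,\Q)\leq\dim H_1(\Gamma,\F_\ell)\leq d_{p'}(\Gamma)\leq d(\Gamma).
\end{equation}
On subgroups of finite index, all four quantities grow at most linearly in the
index. The following approximation problem is well known, cf.\ \cite{Lac},
\cite{AN}, \cite{EL}.

\begin{question}\label{Q}
Let $\Gamma$ be finitely presented, and let $\Gamma_n$ be a descending chain of
normal subgroups of finite index with trivial intersection. Do the terms of
\eqref{chain} for $\Gamma_n$, divided by $[\Gamma:\Gamma_n]$, have the same
limit when $\Gamma$ is infinite?
\end{question}

By a theorem of L\"uck, \cite{Luck}, the first limit is the first $L^2$-Betti
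number. If $\Gamma$ is the fundamental group of a projective manifold, then by a
theorem of Gromov, \cite{Gro}, this number is zero unless $\Gamma$ is
commensurable to a surface group. Gromov's argument uses harmonic forms, and
gives no information on the other terms.

The chains that occur naturally in algebraic geometry come from level
structures. Let $X$ be a smooth connected quasi-projective variety over $\C$,
let $f$ be a smooth projective morphism with target $X$, and put
$\V=R^wf_\ast\Z/\mathrm{torsion}$ for some $w$. Let $\Gamma=\pi_1(X)$, and let
$\Gamma(n)$ be the kernel of the monodromy of $\V/n$. We denote by $r$ the
dimension of the image of the period map of $\V$.

Along the tower $\Gamma(p^m)$, homology with coefficients in $\Q$ or $\F_p$ is
governed by modules over an Iwasawa algebra; see Calegari--Emerton, \cite{CE},
and Bergeron--Linnell--L\"uck--Sauer, \cite{BLLS}. This method does not apply
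to $\F_\ell$ for $\ell\neq p$, nor to nonabelian quotients. Our main result
covers both.

\begin{thm}\label{Main}
Assume that $X$ is projective and $r\geq2$. For every prime $p$ there is a
constant $C$ such that for all $m\geq1$ and all subgroups
$\Gamma'\subset\Gamma(p^m)$ of finite index,
\[
d_{p'}(\Gamma')\leq C\,p^{-(r-1)m}\,[\Gamma:\Gamma'] .
\]
If $f$ is an abelian scheme and $w=1$, then $C$ can be chosen independently
of $p$.
\end{thm}

The subgroup $\Gamma'$ need not be normal or a congruence subgroup, and the
monodromy of $\V$ need not be faithful. The case of curves shows that the
hypothesis $r\geq2$ is needed. Projectivity can be weakened, cf.\ Theorem
\ref{Final}. In particular, for these groups the first three terms in Question
\ref{Q} have the same limit along every chain which eventually enters each
$\Gamma(p^m)$.

For surfaces, the theorem determines the growth of homology in all degrees.

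\begin{cor}\label{Surf}
Let $X$ be a projective surface, with $r=2$. Let $X'\to X$ be a connected finite
cover of degree $n$ on which $\V/p^m$ is constant. Then for every field $k$ of
characteristic different from $p$,
\[
\frac{\dim H_i(X',k)}{n}=
\begin{cases}\chi(X)+O(p^{-m}),&i=2,\\ O(p^{-m}),&i\neq2,\end{cases}
\]
with implied constants independent of $m$, $X'$ and $k$.
\end{cor}

We also obtain an analogue of Gromov's theorem.

\begin{cor}\label{Dich}
Let $X$ be projective, with $r\geq1$. Then either the profinite completion
$\widehat\Gamma$ has an open subgroup isomorphic to the profinite completion of
a surface group of genus at least $2$, or
\[
\lim_{\Gamma'}\frac{d_{p'}(\Gamma')}{[\Gamma:\Gamma']}=0
\]
for every $p$, the limit being taken over the directed set of all subgroups of
finite index.
\end{cor}

Let us compare this with earlier work. Sublinear growth of $d(\Gamma_n)$ itself
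is known for lattices of higher rank, by Ab\'ert--Gelander--Nikolov, \cite{AGN},
in the right-angled case and by Fr\k{a}czyk--Mellick--Wilkens, \cite{FMW}, in
general; see Slutsky, \cite{Slu}, for torsion in $H_1$. These arguments depend on
the higher rank, and do not apply for example to ball quotients. When $X$ has
enough holomorphic $1$-forms, $\Gamma$ virtually maps onto $\Z$ with finitely
generated kernel, which gives sublinear growth along suitable chains; see
Friedl--Vidussi, \cite{FV}, Agol--Stover, \cite{AS}, and Llosa Isenrich--Py,
\cite{LIP}. Theorem \ref{Main} requires neither a locally symmetric structure
nor $1$-forms. It applies to every projective manifold carrying a family of
abelian varieties or of curves with at least two moduli.

We do not bound $d(\Gamma')$, or the number of generators of quotients of order
divisible by $p$. So the last term in Question \ref{Q} is not settled here.

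The proof has two ingredients. Let $X'\to X$ be the cover attached to $\Gamma'$,
and let $Y'\subset X'$ be the curve cut out by hyperplanes whose coefficients are
independent variables $t$. Every finite quotient of $\Gamma'$ is a quotient of the
fundamental group of $Y'$. We regard $Y'$ as a curve over the strict
henselization $K$ of the $p$-adic Gauss valuation in the variables $t$. A point
of $Y'$ of small degree over $K$ moves with $t$, and traces out a $p$-adic disc
of definite size in $X$ on which $\V/p^m$ is constant. Hodge--Tate theory then
forces the Kodaira--Spencer map along the disc to be nearly divisible by $p^m$,
which is impossible for large $m$. This gives the first ingredient: all closed
points of $Y'$ have degree $\gg p^{(r-1)m}$, cf.\ Proposition \ref{Index}. Wild
ramification of congruence covers at generic points of the special fibre was
used by Farb--Kisin--Wolfson, \cite{FKW}, to bound essential dimension.

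The second ingredient is the following result on curves.

\begin{thm}\label{Curve}
Let $K$ be a complete discretely valued field of characteristic $0$ whose residue
field is separably closed of characteristic $p$. Let $Y/K$ be a smooth projective
geometrically connected curve of genus $g\geq2$, all of whose closed points have
degree at least $M$. Then every finite quotient $G$ of
$\pi_1^{\text{\rm\'et}}(Y)$ of order prime to $p$ satisfies
\[
d(G)\leq\frac{48\,(g-1)}{M}.
\]
\end{thm}

The reason is that covers of degree prime to $p$ only see the reduced geometric
special fibre of a regular model, while the genus counts each component with its
multiplicity. The combinatorics is of the kind introduced by Artin--Winters,
\cite{AW}. It is essential to allow imperfect residue fields, as the
multiplicity may come entirely from components that are not geometrically
reduced. For these we use Tanaka's generalization, \cite{Tan}, of the classical
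inequality for the change of genus, cf.\ \cite{Tate}.

Chapter \ref{Prelim} contains the $p$-adic estimates. Theorem \ref{Curve} is
proved in Chapter \ref{Curves}, which is independent of the rest. In Chapter
\ref{Towers} we construct the generic curve and deduce the main results.

\renewcommand{\thesection}{\thechapter.\arabic{section}}

\chapter{Preliminaries}\label{Prelim}

In Section \ref{Der}, we show that a finite extension of small degree has many
integral derivations. In Section \ref{Sen}, we bound the Kodaira--Spencer map
along a disc over which there is a level structure. Section \ref{Ab} gives a
version for abelian schemes with an explicit constant; it is needed only for
the uniformity in $p$.

Valuations $v$ are normalized by $v(p)=1$. We write $\bC$ for a complete
algebraically closed extension of $\Q_p$, and ignore Tate twists.

\section{Extending derivations}\label{Der}

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$,
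with ring of integers $\OO$ and uniformizer $\varpi$. Let $K'/K$ be a finite
extension, with ring of integers $\OO'$. The \emph{size} of an $\OO'$-module
$\bigoplus\OO'/b_i$ of finite length is $\sum v(b_i)$; it is proportional to the
length.

Let $\partial_1,\dots,\partial_n$ be derivations of $\OO$. For
$a\in\Lambda=\OO'^{\,n}$, the derivation $\sum a_\nu\partial_\nu:K\to K'$
extends uniquely to a derivation $\partial_a$ of $K'$. Let
\[
\Lambda'=\{a\in\Lambda\mid\partial_a(\OO')\subset\OO'\}.
\]

\begin{lem}\label{Different}
The size of $\Lambda/\Lambda'$ is less than $v([K':K])+v(\varpi)$.
\end{lem}

\begin{proof}
Choose generators $z_1,\dots,z_s$ of the $\OO$-algebra $\OO'$. Then $\OO'$ is a
regular quotient of a localization of $\OO[Z_1,\dots,Z_s]$ at a maximal ideal, so
it is defined there by $s$ polynomials $F_1,\dots,F_s$. Let
$J=(\partial F_i/\partial Z_j)(z)$. Differentiating $F(z)=0$ gives
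\[
J\cdot\partial_az=-\sum_\nu a_\nu(\partial_\nu F)(z),
\]
where $\partial_\nu$ is applied to the coefficients of $F$. We have
$a\in\Lambda'$ if and only if $\partial_az\in\OO'^{\,s}$. Hence
$\Lambda/\Lambda'$ embeds into the cokernel of $J$, which has size $v(\det J)$.

As $\OO'$ is a finite flat complete intersection over $\OO$, the element
$\det J$ generates the different $\mathfrak D$ defined by the trace form,
\cite[\S10]{Kunz}. Let $\delta=[K':K]$. The trace of $(\varpi\delta)^{-1}$ is
$\varpi^{-1}$, so $(\varpi\delta)^{-1}\notin\mathfrak D^{-1}$. Thus
$v(\det J)<v(\varpi\delta)$.
\end{proof}

\section{Level structures on discs}\label{Sen}

We use the geometric Sen operator, constructed by Pan, \cite{Pan}, for curves and
by Rodr\'iguez Camargo in general. If $W$ is an affinoid with a toric chart
$T_1,\dots,T_n$, we write $\widetilde W\to W$ for the $\Z_p^n$-cover obtained by
extracting all $p$-power roots of the $T_i$.

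\begin{thm}[{\cite[Theorem 1.0.3 and \S3]{RC}}]\label{SenOp}
Let $W$ be a smooth rigid space over $\bC$ and $\LL$ a $\Z_p$-local system on
$W$. There is an $\widehat\OO$-linear map of pro-\'etale sheaves
\[
\Theta:\LL\otimes\widehat\OO\to\LL\otimes\widehat\OO\otimes\Omega^1_W,
\]
compatible with pullback along morphisms of smooth rigid spaces, with the
following local description. Suppose that $W$ has a toric chart, and that
$\LL\otimes\widehat\OO$ has a basis over $\widetilde W$ in which all sufficiently
small $\gamma\in\Z_p^n$ act by $\exp(\sum\gamma_i\theta_i)$, for commuting
matrices $\theta_i$ over $\OO(W)$. Then $\Theta=\sum\theta_i\dlog T_i$ in this
basis.
\end{thm}

The sign convention for $\Theta$ will play no role. For a tangent vector $\xi$ at
$x\in W(\bC)$, we get an endomorphism $\Theta(\xi)$ of $\LL_x\otimes\bC$. We
measure it using the lattice $\LL_x\otimes\OO_\bC$.

Let $\T$ be the affinoid torus with ring of functions
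$R=\bC\langle T^{\pm1}\rangle$. The next lemma is Faltings' descent for small
representations, \cite{Fal}. We include the argument to keep track of the
exponent.

\begin{lem}\label{Small}
Let $\LL$ be a $\Z_p$-local system on $\T$ such that $\LL/p^m$ is constant, with
$m\geq5$. Then $\|\Theta(T\partial_T)\|\leq|p|^{m-2}$ at every point.
\end{lem}

\begin{proof}
Let $\Pi$ be the Galois group of the universal pro-finite \'etale cover of $\T$,
let $\widetilde R^+$ be the completed ring of integral functions on this cover,
and let $\kappa:\Pi\to\Z_p$ be the Kummer character of $T$. By almost purity and
the computation of the cohomology of the toric tower,
\cite[Lemmas 4.10, 5.5]{Sch}, the cokernel of
\begin{equation}\label{H1}
R^+/p^3\to H^1(\Pi,\widetilde R^+/p^3),\qquad B\mapsto B\kappa,
\end{equation}
is killed by $p^2$.

The action of $\Pi$ on $\LL\otimes\widetilde R^+$ is given in a basis by a matrix
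cocycle $c$. Suppose that for some $n\geq m$ we have
\[
c(g)=A^{\kappa(g)}+p^nu(g),
\]
with $u$ integral and $A\equiv1\bmod p^{m-2}$ a matrix over $R^+$. In a basis of
$\LL$, this holds with $n=m$ and $A=1$. As $m-2\geq3$, the reduction of $u$
modulo $p^3$ is an additive cocycle. By \eqref{H1}, there are matrices $B$ over
$R^+$ and $b$ over $\widetilde R^+$ with
\[
p^2u(g)\equiv B\kappa(g)+g(b)-b\bmod p^3 .
\]
Put $P=1-p^{n-2}b$. Since $(n-2)+(m-2)\geq n+1$, we find
\[
P^{-1}c(g)\,g(P)\equiv A^{\kappa(g)}+p^{n-2}B\kappa(g)
\equiv(A+p^{n-2}B)^{\kappa(g)}\bmod p^{n+1}.
\]
Repeating this and passing to the limit, we obtain a basis of
$\LL\otimes\widetilde R^+$ in which $c=A^\kappa$, with
$A\equiv1\bmod p^{m-2}$. This basis is defined over $\widetilde\T$, so
$\Theta(T\partial_T)=\log A$.
\end{proof}

Now let $X$ be a smooth variety over a finite extension $K_0$ of $\Q_p$, and $f$
a smooth projective morphism with target $X$. Put
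$\LL=R^wf_\ast\Z_p/\mathrm{torsion}$. Let $E$ be the associated graded of the
relative de Rham cohomology in degree $w$, and let
\[
\theta:E\to E\otimes\Omega^1_X
\]
be the Kodaira--Spencer map, i.e.\ the graded of the Gauss--Manin connection. We
denote by $\II\subset\Omega^1_X$ the coherent subsheaf generated by the matrix
coefficients of $\theta$.

\begin{prop}\label{Disc}
Let $U\subset X^{\mathrm{an}}$ be an open affinoid and $\eta\in\II(U)$. There is
a constant $c$ such that for all $m\geq5$ and all $\varphi:\T\to U_\bC$ for
which $\varphi^\ast\LL/p^m$ is constant, the tangent vector $\xi=\varphi'(1)$
satisfies $v(\eta(\xi))\geq m-c$.
\end{prop}

\begin{proof}
Cover $U$ by finitely many affinoids $W$ with toric charts on which $E$ is free,
and write $\theta=\sum\theta_i\dlog T_i$. Taking $\mathrm{gr}^0$ in the relative
de Rham comparison, \cite[Theorem 8.8]{Sch}, gives an isomorphism
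\[
\LL\otimes\mathrm{gr}^0\OO\mathbb B_{\mathrm{dR}}\cong
E\otimes\mathrm{gr}^0\OO\mathbb B_{\mathrm{dR}}
\]
compatible with the graded connections. Over the geometric toric tower,
$\mathrm{gr}^0\OO\mathbb B_{\mathrm{dR}}=\widehat\OO[V_1,\dots,V_n]$, its graded
connection is $-\sum\partial/\partial V_i\otimes\dlog T_i$, and
$\gamma\in\Z_p^n$ acts by $V_i\mapsto V_i+\gamma_i$; cf.\
\cite[Corollary 6.15]{Sch} and \cite[\S2]{LZ}. Passing to kernels, we see that
$\LL\otimes\widehat\OO$ has the basis $\exp(\sum V_i\theta_i)e$, where $e$ runs
through a basis of $E$. In this basis $\gamma$ acts by
$\exp(\sum\gamma_i\theta_i)$. After base change to $\bC$, we therefore have an
isomorphism $\LL\otimes\widehat\OO\cong E\otimes\widehat\OO$ over $\widetilde W$
which carries $\Theta$ to $\theta$.

On an affinoid perfectoid cover of $\widetilde W$ trivializing $\LL$, this
isomorphism and its inverse are matrices of bounded functions. Hence
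$\|\theta(\xi)\|\leq C\|\Theta(\xi)\|$ for all tangent vectors $\xi$ at points of
$W(\bC)$, with $C$ independent of $\xi$. For $\xi=\varphi'(1)$, compatibility
with pullback and Lemma \ref{Small} give $\|\Theta(\xi)\|\leq|p|^{m-2}$.
Finally, $\eta|_W$ is a fixed $\OO(W)$-linear combination of the coefficients
of $\theta$.
\end{proof}

\section{Abelian schemes}\label{Ab}

\begin{lem}\label{AbKS}
Let $p$ be odd, let $\OO'$ be a complete discrete valuation ring of mixed
characteristic $(0,p)$, and let $\partial$ be a derivation of $\OO'$. Let
$A/\OO'$ be an abelian scheme such that all geometric $p^m$-torsion points of the
generic fibre of $A^\vee$ are defined over $\OO'$. Then the matrix coefficients
of the Kodaira--Spencer map
\[
\theta(\partial):H^0(A,\Omega^1_{A/\OO'})\to H^1(A,\OO_A)
\]
have valuation at least $m-\frac1{p-1}$.
\end{lem}

\begin{proof}
Write $\omega=H^0(A,\Omega^1_{A/\OO'})$. A point $P\in A^\vee[p^m](\OO')$ is a
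line bundle on $A$ whose $p^m$-th power is trivial. On a suitable affine open
cover it has transition functions $g_{ij}$, and there are units $u_i$ with
$u_i/u_j=g_{ij}^{p^m}$. The forms $du_i/u_i$ glue modulo $p^m$ to an element
$\alpha(P)\in\omega/p^m$.

Lift $\partial$ to derivations $\partial_i$ on the members of the cover. Then
$\theta(\partial)\alpha(P)$ is represented, up to sign, by the cocycle
\[
\frac{(\partial_i-\partial_j)u_i}{u_i}\equiv
\frac{\partial_iu_i}{u_i}-\frac{\partial_ju_j}{u_j}\bmod p^m,
\]
which is a coboundary. So $\theta(\partial)\alpha(P)=0$ modulo $p^m$.

Embed $\OO'$ into $\bC$. Up to sign, $\alpha$ is the reduction of the Hodge--Tate
map $T_pA^\vee\to\omega\otimes\OO_\bC$, cf.\ \cite{Col}. By
\cite[Th\'eor\`eme II.1.1]{Far}, the $\OO_\bC$-span of the image of this map
contains $p^{1/(p-1)}\omega$. The lemma follows.
\end{proof}

\chapter{Curves without points of small degree}\label{Curves}

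In this chapter we prove Theorem \ref{Curve}, and keep its notation. Let $\OO$ be
the ring of integers of $K$, and $k$ its residue field.

By resolution of singularities for excellent surfaces, $Y$ has a regular
projective model $\mathcal Y/\OO$ whose reduced special fibre is a divisor with
strict normal crossings, cf.\ \cite[\S\S8.3, 9.2]{Liu}. We choose one with the
least possible number of components. The points where two components meet are
called \emph{nodes}. All degrees are taken over $k$.

\section{Geometric multiplicities}

Let $C$ be a component of the special fibre. It is a regular curve, and it is
geometrically irreducible because $k$ is separably closed. Let $m_C$ be its
multiplicity in the special fibre, $n_C$ the number of nodes on it, and
$k_C=H^0(C,\OO_C)$. Let $\mu_C$ be the multiplicity of $C_{\bar k}$ at its
generic point, let $\widetilde C$ be the normalization of
$(C_{\bar k})_{\mathrm{red}}$, and let $g_C$ be its genus.

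The map $\widetilde C\to C$ is the normalization in a purely inseparable
extension, so it is a universal homeomorphism. The degree of a divisor on $C$ is
$\mu_C$ times the degree of its pullback to $\widetilde C$.

\begin{lem}\label{Mult}
For every component $C$, the following hold.
\begin{enumerate}
\item[(i)] Every closed point $x\in C$ has $\deg x\geq\mu_C$.
\item[(ii)] $\deg\omega_C\geq\mu_C(2g_C-2)$.
\item[(iii)] $m_C\mu_C\geq M$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by pulling back the Cartier divisor $x$. By Tanaka's theorem,
\cite[Theorem 1.1]{Tan}, applied over $k_C$, the pullback of $\omega_C$ to
$\widetilde C$ is $\omega_{\widetilde C}(D)$ for an effective divisor $D$. This
gives (ii).

Part (iii) is standard, cf.\ \cite[\S9.1]{BLR}; we recall the argument. The field
$k(C)$ generates the function field of $\widetilde C$ over $\bar k$, so it
contains a function $\phi$ with $d\phi\neq0$ on $\widetilde C$. As $k$ is
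infinite, there is $a\in k$ such that $\phi-a$ has a simple zero on
$\widetilde C$ above a point $x$ which is not a node. Then
$\dim_k\OO_{C,x}/(\phi-a)=\mu_C$. Lift $\phi-a$ to $F\in\OO_{\mathcal Y,x}$.
Since $\OO$ is henselian, $\OO_{\mathcal Y,x}/F$ is finite and flat over $\OO$,
of rank $m_C\mu_C$. Its generic fibre contains a closed point of $Y$ of degree at
most $m_C\mu_C$.
\end{proof}

\section{The size of the special fibre}

The reduced special fibre has intersection number zero with the full fibre.
Adjunction therefore gives
\begin{equation}\label{Adj}
2g-2=\sum_Cm_Ca_C,\qquad a_C=\deg\omega_C+\sum_{\text{nodes }x\in C}\deg x .
\end{equation}
Some terms may be negative, and we first dispose of these.

Call $C$ \emph{simple} if $C\cong\PP^1_{k_C}$, $n_C\leq2$, and all nodes on $C$
are $k_C$-rational. Then $a_C\leq0$, so not all components are simple. Start from
a simple component $C_0$ with exactly one node, and follow the chain
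$C_0,C_1,\dots$ of adjacent components up to the first one, $C_{s+1}$, which is
not simple. It exists because the fibre is connected. We call $C_0,\dots,C_s$ a
\emph{twig}. Distinct twigs are disjoint, and the components outside the twigs
form a connected curve, the \emph{core}.

For $C$ in the core, write $n_C=c_C+t_C$, where $t_C$ is the number of nodes at
which a twig is attached. Put
\[
u_C=2g_C-2+c_C+\tfrac12t_C,\qquad U=\sum_{C\text{ in the core}}\max(u_C,0).
\]

\begin{lem}\label{Core}
One has $U\leq(2g-2)/M$.
\end{lem}

\begin{proof}
Consider a twig $C_0,\dots,C_s$, attached to $C_{s+1}$ at the node $x$. Its
components all have the same field of constants $k'=k(x)$. Write
$m_j=m_{C_j}$ and $m_{-1}=0$, and for $j\leq s$ write $C_j^2=-e_j[k':k]$. Then
\[
e_jm_j=m_{j-1}+m_{j+1}.
\]
If $e_j=1$, then $C_j$ can be contracted to a regular point,
\cite[Theorem 9.3.8]{Liu}. Its one or two neighbours are distinct and meet it
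transversally in distinct $k'$-rational points, so the new special fibre again
has strict normal crossings. This contradicts the choice of $\mathcal Y$.

Thus $e_j\geq2$, the differences $m_{j+1}-m_j$ are at least $m_0$, and
$m_{s+1}\geq2m_0$. The contribution of the twig to \eqref{Adj} is
\[
-m_0\deg x\geq-\tfrac12m_{s+1}\deg x .
\]
Hence $2g-2\geq\sum m_Cw_C$, summed over the core, where $w_C$ is defined like
$a_C$ but with the nodes on twigs counted with weight $\frac12$. By Lemma
\ref{Mult} (i) and (ii), we have $w_C\geq\mu_Cu_C$.

We claim that also $w_C\geq0$. If the core is irreducible, its term need only be
considered when $u_C>0$, and then this is clear. So assume that the core is
reducible, so that $c_C\geq1$. Dividing by $[k_C:k]$ turns $w_C$ into
\[
2p_a-2+\alpha+\tfrac12\beta .
\]
Here $p_a=\dim_{k_C}H^1(C,\OO_C)$, and $\alpha\geq1$ and $\beta\geq0$ are the
total degrees over $k_C$ of the two kinds of nodes. If this is negative, then
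$p_a=0$, $\alpha=1$ and $\beta\leq1$. So $C$ is a regular conic with a rational
point, and it is simple. If $\beta=0$, it is the start of a twig; if $\beta=1$, a
twig is attached to a simple component. Both are impossible.

We may therefore discard the terms with $u_C\leq0$. If any terms remain, then
$2g-2\geq\sum_{u_C>0}m_C\mu_Cu_C\geq MU$, by Lemma \ref{Mult} (iii). Otherwise
$U=0$.
\end{proof}

Call $C$ \emph{principal} if $g_C\geq1$ or $n_C\geq3$. Principal components lie in
the core. Let $b$ be the first Betti number of the dual graph of the special
fibre.

\begin{lem}\label{Count}
One has $b+\sum_{C\text{ principal}}(2g_C+n_C+1)\leq16U+8$.
\end{lem}

\begin{proof}
If $u_C>0$, then $u_C\geq\frac12$, and
\[
2g_C+n_C+1\leq2u_C+5\leq12u_C .
\]
If the core is irreducible, then $b=0$, and the sum is at most $\max(12U,5)$.

Otherwise, let $\lambda$ be the number of components of the core with $c_C=1$.
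From $\sum(c_C-2)=2b-2$ we get
\[
2b+\lambda-2=\sum\max(c_C-2,0)\leq U .
\]
A principal component with $u_C\leq0$ has $(g_C,c_C,t_C)=(0,1,2)$, and
contributes $4$. So the total is at most $b+12U+4\lambda\leq12U+4(U+2)$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{Curve}]
Let $Z\to Y$ be the connected \'etale cover with group $G$, and let $\mathcal Z$
be the normalization of $\mathcal Y$ in $Z$. It is finite over $\mathcal Y$, and
its special fibre is connected, as $\OO$ is henselian.

We apply Abhyankar's lemma, \cite[XIII, \S5]{SGA1}. Over the strict
henselization $A$ of $\mathcal Y$ at a closed point, each connected component of
$\mathcal Z$ is a quotient of $\Spec A[s^{1/n}]$ or of
$\Spec A[s^{1/n},s'^{1/n}]$. Here $n$ is prime to $p$, and $s$, resp.\ $s,s'$, are
equations of the components through the point. This has two consequences. First,
through a point of $\mathcal Z$ above a component $C$ there passes exactly one
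component lying over $C$. Second, the reduced special fibre of $\mathcal Z$ is
\'etale over that of $\mathcal Y$ away from the nodes.

Let $C'$ be a component over $C$, with stabilizer $D\subset G$. The kernel $I$ of
the action of $D$ on $C'$ is a tame inertia group, so it is cyclic. The group
$D/I$ is the Galois group of a connected \'etale cover of $C$ minus its nodes,
and hence of $\widetilde C$ minus $n_C$ points. Its order is prime to $p$, so
\cite[XIII, Corollaire 2.12]{SGA1} gives
\[
d(D)\leq2g_C+n_C+1 .
\]
If $C$ is not principal, this cover is trivial or a Kummer cover of
$\mathbb G_m$. So $C'$ has exactly one point $z$ above each node of $C$. Then $D$
fixes $z$, and so it stabilizes the other component through $z$ as well.

The group $G$ acts without inversion on the dual graph of the special fibre of
$\mathcal Z$. This graph is connected, and the quotient is the dual graph for
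$\mathcal Y$. Lift a maximal tree of the quotient. By \cite[I.5.4]{Serre}, $G$ is
generated by the stabilizers of the vertices of the lifted tree and $b$ further
elements.

Choose a root of the tree, which is principal if there is any principal
component. The stabilizer of a non-principal vertex other than the root is
contained in the stabilizer of the next vertex towards the root, so it may be
omitted. If there is no principal component, then $b\leq1$ and $d(G)\leq4$.
Otherwise Lemma \ref{Count} applies. In both cases, Lemma \ref{Core} gives
\[
d(G)\leq16U+8\leq\frac{32(g-1)}{M}+8 .
\]
As $Y$ has an effective canonical divisor, $M\leq2g-2$, and so
$8\leq16(g-1)/M$.
\end{proof}

\chapter{Congruence towers}\label{Towers}

We return to $X$, $f$, $\V$ and $\Gamma$ as in the introduction. By a theorem of
Bakker--Brunebarbe--Tsimerman, \cite[Theorem 1.1]{BBT}, the period map of $\V$ is
the composite of a dominant morphism $X\to S$ to a quasi-projective variety and a
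closed immersion of $S^{\mathrm{an}}$ into the arithmetic quotient of the period
domain. Thus $r=\dim S$. Until the proof of Corollary \ref{Dich}, we assume that
$r\geq2$, and that the following condition holds.
\begin{itemize}
\item[$(\ast)$] There are a projective compactification
$\overline S\subset\PP^N$ of $S$ and a closed subset $B\subset\overline S$ of
codimension at least $2$, such that $h:X\to\PP^N$ is proper over
$\PP^N\setminus B$.
\end{itemize}
If $X$ is projective, one can take $B=\emptyset$. The condition also holds for
Shimura varieties of Hodge type whose minimal compactification has boundary of
codimension at least $2$, for instance Picard modular varieties of dimension at
least $2$.

\section{The generic curve}

As before, let $\II\subset\Omega^1_X$ be generated by the matrix coefficients of
the Kodaira--Spencer map.

\begin{lem}\label{Forms}
The image of $h^\ast\Omega^1_{\PP^N}\to\Omega^1_X$ is contained in $\II$.
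\end{lem}

\begin{proof}
This can be checked locally in the analytic topology. A holomorphic function on
$S^{\mathrm{an}}$ extends locally to the quotient of the period domain. So its
pullback to $X$ is locally the pullback of a holomorphic function on the period
domain. The differential of the period map is the Kodaira--Spencer map,
\cite{Gri}, and the lemma follows from the chain rule.
\end{proof}

Suppose that $\dim X>r$. A general hyperplane section of $X$ is smooth and
connected, and its fundamental group surjects onto $\Gamma$, \cite[II.1.2]{GM}.
It dominates $S$, because the generic fibre of $h$ is proper of positive
dimension. The properness in $(\ast)$ and Lemma \ref{Forms} pass to it. The
preimage of a subgroup $\Gamma'\subset\Gamma(p^m)$ has the same index, acts
trivially on $\V/p^m$, and surjects onto $\Gamma'$. So in bounding
$d_{p'}(\Gamma')$ we may, and do, assume that $\dim X=r$.

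Choose a finitely generated field $F\subset\C$ over which $X,f,h,B$ are defined.
Let $x_0,\dots,x_N$ be the coordinates on $\PP^N$, and let $t=(t_{ji})$ be
independent variables, for $1\leq j\leq r-1$ and $0\leq i\leq N$. Define
$Y\subset X_{F(t)}$ by
\begin{equation}\label{Hyper}
\sum_{i=0}^Nt_{ji}\,x_i=0,\qquad j=1,\dots,r-1 .
\end{equation}
The linear space \eqref{Hyper} does not meet $B$, so $Y$ is proper. By Bertini's
theorems, \cite[\S I.6]{Jou}, it is a smooth geometrically connected curve, and so
is its preimage in any connected finite \'etale cover of $X_{\bar F}$. The genus
$g$ of $Y$ is at least $2$, because the period map is nonconstant on $Y$,
\cite{Gri}.

Fix a prime $p$. As $\Q_p$ has infinite transcendence degree, we can choose an
embedding $\bar F\subset\overline\Q_p$ which maps $F$ into a finite extension
$K_0$ of $\Q_p$. It identifies the finite \'etale covers of $X_\C$ with those of
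$X_{\overline\Q_p}$.

Let $\bC$ be the completion of an algebraic closure of $\overline\Q_p(t)$, for an
extension of the Gauss valuation. For a finite extension $K_1/K_0$, let
$K\subset\bC$ be the completed maximal unramified extension of the completion of
$K_1(t)$. This is a discretely valued field with separably closed residue field,
and a uniformizer $\varpi$ of $K_1$ is a uniformizer of $K$. The derivations
$\partial/\partial t_{ji}$ extend through \'etale extensions and completion to
$K_1$-linear derivations of $K$ which preserve $\OO_K$.

\section{Degrees of points}

\begin{prop}\label{Index}
There is a constant $c_0$, depending only on the data chosen above and not on
$K_1$, with the following property. Let $X'\to X_{K_1}$ be finite \'etale, and
assume that $\LL/p^m$ is constant on $X'_{\overline\Q_p}$. Let $Y'$ be the
preimage of $Y_K$. Then every closed point $y\in Y'$ satisfies
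\[
v([K(y):K])\geq(r-1)m-c_0 .
\]
\end{prop}

\begin{proof}
We may assume that $m\geq5$. Cover $X_{K_0}$ by finitely many affine opens $V$,
on each of which some coordinate $x_{i(V)}$ does not vanish. Each
$V^{\mathrm{an}}$ is an increasing union of affinoids of the form
\[
U_V=\{|z_1|\leq1,\dots,|z_s|\leq1\},
\]
where the $z_k$ generate the $K_0$-algebra $\OO(V)$. As $Y_\bC^{\mathrm{an}}$ is
quasi-compact, we can choose the $U_V$ so that they cover $Y(\bC)$. These choices
do not depend on $K_1$, $m$ or $X'$.

Let $K'=K(y)$, embedded into $\bC$ over $K$, with ring of integers $\OO'$. Choose
$V$ such that the image of $y$ lies in $U_V$. Define $\Lambda'\subset\Lambda$ as
in Section \ref{Der}, using the derivations $\partial/\partial t_{ji}$. Let
$a=(a_{ji})\in\Lambda'$. By the Leibniz rule, the Taylor expansion
\[
\tau(b)=\sum_{n\geq0}\partial_a^n(b)\,\frac{p^{2n}(T-1)^n}{n!}
\]
defines a homomorphism of $K_1$-algebras $K'\to\bC\langle T^{\pm1}\rangle$. It
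converges, and maps $\OO'$ to power-bounded elements, because $\partial_a$
preserves $\OO'$.

Composing with $y:\Spec K'\to X'$ gives a map $\T\to X'^{\,\mathrm{an}}_\bC$. Its
projection $\varphi$ to $X_\bC^{\mathrm{an}}$ lands in $U_V$, since
$z_k(y)\in\OO'$. By construction $\varphi^\ast\LL/p^m$ is constant, and
\[
du(\varphi'(1))=p^2\,\partial_a(u(y))\qquad\text{for all }u\in\OO(V).
\]
Apply this to $u_i=x_i/x_{i(V)}$. By Lemma \ref{Forms}, we have $du_i\in\II(V)$.
So Proposition \ref{Disc} gives $v(\partial_au_i(y))\geq m-c$, where $c$ depends
only on the finitely many $U_V$ and $u_i$.

Choose $i_0$ such that $|u_{i_0}(y)|$ is maximal; this maximum is at least $1$.
Put $\xi_i=u_i(y)/u_{i_0}(y)\in\OO'$. The quotient rule gives
\begin{equation}\label{Slow}
v(\partial_a\xi_i)\geq m-c\qquad\text{for all }a\in\Lambda'\text{ and all }i .
\end{equation}
Now differentiate the equations $\sum_it_{ji}\xi_i=0$. We obtain
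\[
\lambda_j(a):=\sum_i\xi_ia_{ji}=-\sum_it_{ji}\,\partial_a\xi_i .
\]
The $\OO'$-linear map $(\lambda_1,\dots,\lambda_{r-1}):\Lambda\to\OO'^{\,r-1}$ is
surjective, because $\xi_{i_0}=1$. By \eqref{Slow}, each $\lambda_j$ has
valuation at least $m-c$ on $\Lambda'$. So $\Lambda/\Lambda'$ has size at least
$(r-1)(m-c)$, and Lemma \ref{Different} gives
\begin{equation}\label{Degree}
v([K':K])>(r-1)(m-c)-v(\varpi).
\end{equation}
Since $v(\varpi)\leq1$, this proves the proposition.
\end{proof}

\begin{prop}\label{IndexAb}
Assume that $f:A\to X$ is an abelian scheme and $w=1$. For all but finitely many
$p$, the embedding of $\bar F$ can be chosen so that the conclusion of
Proposition \ref{Index} holds with $c_0=0$, provided that $K_1$ contains $\mu_p$
and that $A^\vee[p^m]$ is constant on $X'$.
\end{prop}

\begin{proof}
Spread out over a finitely generated ring $R\subset F$ with fraction field $F$.
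After localizing $R$, we have a smooth $R$-scheme $\mathcal X$ with an abelian
scheme over it, a morphism $h:\mathcal X\to\PP^N_R$ and a closed subscheme
$\mathcal B\subset\PP^N_R$, with the following properties. The fibres of
$\mathcal B$ have dimension at most $r-2$, the map $h$ is proper over the
complement of $\mathcal B$, and Lemma \ref{Forms} holds over $R$.

By Noether normalization, $R[1/D]$ is finite over a polynomial ring over
$\Z[1/D]$, for some integer $D\geq1$. For $p\nmid D$, send the variables to
algebraically independent elements of $\Z_p$. This extends to an embedding
$R\subset\OO_{K_0}$, for some finite extension $K_0/\Q_p$. We also assume that
$p>r$.

Let $y\in Y'(K')$, and write $h(y)=(\xi_0:\dots:\xi_N)$ with $\xi_i\in\OO'$ and
$\xi_{i_0}=1$. The reductions of the $t_{ji}$ are algebraically independent over
the residue field of $K_0$. So the reduction of the linear space \eqref{Hyper}
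does not meet $\mathcal B$. By properness, the image of $y$ in $X$ extends to a
point of $\mathcal X(\OO')$.

Let $a\in\Lambda'$. By the integral form of Lemma \ref{Forms}, each
$\partial_a\xi_i$ is an $\OO'$-linear combination of matrix coefficients of
$\theta(\partial_a)$ for the abelian scheme $A_y/\OO'$. So Lemma \ref{AbKS} gives
\eqref{Slow} with $c=\frac1{p-1}$. As $v(\varpi)\leq\frac1{p-1}$, the inequality
\eqref{Degree} becomes
\[
v([K':K])>(r-1)m-\frac r{p-1}\geq(r-1)m-1 .
\]
The left side is an integer, which gives the result.
\end{proof}

\section{Conclusion}

We can now prove the main theorem, in a form which contains Theorem \ref{Main}.

\begin{thm}\label{Final}
Assume that $r\geq2$ and that $(\ast)$ holds. For every prime $p$ there is a
constant $C$ such that
\[
\max\bigl(1,d_{p'}(\Gamma')\bigr)\leq C\,p^{-(r-1)m}\,[\Gamma:\Gamma']
\]
for all $m\geq1$ and all subgroups $\Gamma'\subset\Gamma(p^m)$ of finite index.
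If $f$ is an abelian scheme and $w=1$, then $C$ can be chosen independently
of $p$.
\end{thm}

\begin{proof}
Let $G$ be a finite quotient of $\Gamma'$ of order prime to $p$, and let
$X''\to X'\to X$ be the corresponding covers. Choose $K_1$ such that both are
defined over $K_1$, with $X''\to X'$ a torsor under the constant group $G$.

The preimages $Y''\to Y'$ of $Y_K$ are geometrically connected. So $G$ is a
quotient of $\pi_1^{\text{\rm\'et}}(Y')$, and the genus $g'$ of $Y'$ satisfies
$g'-1=(g-1)[\Gamma:\Gamma']$. By Proposition \ref{Index}, all closed points of
$Y'$ have degree at least $M=p^{(r-1)m-c_0}$. Theorem \ref{Curve} gives
\[
d(G)\leq\frac{48(g'-1)}{M}=48(g-1)\,p^{c_0}\cdot p^{-(r-1)m}\,[\Gamma:\Gamma'] .
\]
The right side is at least $1$, because $M\leq2g'-2$.

In the case of an abelian scheme, we can enlarge $K_1$ so that the conditions of
Proposition \ref{IndexAb} hold. Then we may take $c_0=0$ for all but finitely
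many $p$, and $g$ does not depend on $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Surf}]
By \eqref{chain} and Theorem \ref{Final}, the dimensions of $H_0(X',k)$ and
$H_1(X',k)$ are at most $Cp^{-m}n$. Poincar\'e duality gives the same bound in
degrees $3$ and $4$. The formula in degree $2$ follows from
$\chi(X')=n\chi(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Dich}]
If $r\geq2$, the limit vanishes by Theorem \ref{Final}. So let $r=1$. The Stein
factorization of $X\to S$ is a fibration over a curve; let $\Phi$ be a general
fibre. There is an exact sequence
\[
\pi_1(\Phi)\to\Gamma\to Q\to1,
\]
where $Q$ is the orbifold fundamental group of the base, cf.\
\cite[Lemma 4.2]{CKO}. The monodromy of $\V$ is infinite, since the period map is
not constant, and it is finite on $\pi_1(\Phi)$. Hence $Q$ is infinite, and so it
is virtually a surface group of genus at least $1$.

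Let $H\subset\widehat\Gamma$ be the closure of the image of $\pi_1(\Phi)$. It is
topologically finitely generated, and $\widehat\Gamma/H=\widehat Q$. For
$\Gamma'$ of finite index, let $a=[H:H\cap\widehat{\Gamma'}]$, and let $b$ be the
index of the image of $\Gamma'$ in $Q$. Then $[\Gamma:\Gamma']=ab$, and by
Schreier's bound $\widehat{\Gamma'}$ is topologically generated by $O(a+b)$
elements.

If $H$ is infinite, then $a$ and $b$ both tend to infinity, and the limit is
zero. If $H$ is finite, then some open subgroup of $\widehat\Gamma$ is the
profinite completion of a surface group. If its genus is $1$, the limit is again
zero. Otherwise we are in the first case of the corollary.
\end{proof}

\end{document}
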